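\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{asmp}[prop]{Assumption}

\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\BR}{{\mathbb{R}}}
\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\BG}{{\mathbb{G}}}
\newcommand{\gC}{\Gamma}
\newcommand{\gc}{\gamma}
\newcommand{\gD}{\Delta}
\newcommand{\gL}{\Lambda}
\newcommand{\gS}{\Sigma}
\newcommand{\gep}{\epsilon}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

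\title{Higher rank $S$-arithmetic groups which are invariably generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kantor, Lubotzky and Shalev asked which arithmetic groups are invariably generated. We prove that if $\BG$ is a simply connected Chevalley group of rank at least three, of any type, and $R\ne\BZ$ is a subring of $\BQ$, then every finite index subgroup of $\BG(R)$ is invariably generated. There is a similar result for spin and unitary groups. The main step is a counting argument in $\SL_2(\BQ)$, which also proves the conjecture of Lyndon and Ullman on groups generated by two rational parabolic elements.
\end{abstract}

\maketitle

Choose one element from each conjugacy class of a group $\gC$. If the chosen elements generate $\gC$ however the choice is made, then $\gC$ is called {\it invariably generated}, or IG. Equivalently, no proper subgroup meets all the conjugacy classes. Finite groups are IG by a theorem of Jordan. Hence, in any group $\gC$, a subgroup which meets all the conjugacy classes
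\begin{enumerate}
\item maps onto every finite quotient of $\gC$, and
\item is equal to $\gC$ if it has finite index.
\end{enumerate}

Kantor, Lubotzky and Shalev \cite{KLS} showed that a linear group which is not virtually solvable is never invariably generated by finitely many conjugacy classes. They asked whether such a group can be IG at all, whether $\SL_n(\BQ)$ is IG, and whether for arithmetic groups IG goes together with the Congruence Subgroup Property (CSP). Gelander \cite{Gel} proved that lattices in rank one simple Lie groups are not IG, and Gelander and Meiri \cite{GM} gave a ping-pong criterion for the failure of IG in higher rank. We show that over $\BQ$, as soon as one prime is inverted, IG holds in great generality.

\begin{thm}\label{thm:chevalley}
Let $\BG$ be a simply connected simple Chevalley group, not of type $A_1$, $A_2$ or $G_2$, and let $R\neq\BZ$ be a subring of $\BQ$. Then every finite index subgroup of $\BG(R)$ is IG.
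\end{thm}

For example, $E_8(\BQ)$ and $\mathrm{Spin}_{n,n}(\BQ)$, $n\ge3$, are IG, and so is every congruence subgroup of $E_8(\BZ[1/2])$. The assertion about subgroups is not formal, since IG need not pass to finite index subgroups \cite{GL,Min}. All these groups have the CSP \cite{Ra76}, in agreement with the suggestion of \cite{KLS}, but the proof does not use it. Theorem \ref{thm:chevalley} is deduced from Theorem \ref{thm:general} below, which also covers non-split groups.

The proof passes through an old problem on $2\times2$ matrices. Put
$$
u=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad l_q=\begin{pmatrix}1&0\\q&1\end{pmatrix},\qquad \gL_q=\langle u,l_q\rangle .
$$
For $|q|\ge4$ the group $\gL_q$ is free. It is conjectured that it is never free for rational $q$ with $0<|q|<4$. The problem goes back to Lyndon and Ullman \cite{LU}, and was also posed by Merzlyakov \cite[15.83]{Kou}. Kim and Koberda \cite{KK} verified it for many families of $q$, and in \cite{BFMV} it is derived from the Greenberg--Shalom hypothesis on commensurators. We need, and prove, a stronger statement.

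\begin{thm}\label{thm:LU}
Let $q\in\BQ$ with $0<|q|<4$. Then $\gL_q$ is not free. If $q\notin\BZ$, then its abelianization is finite.
\end{thm}

\medskip

Let $\BG\le\GL_d$ be a simply connected, absolutely almost simple algebraic group over $\BQ$, and write $\BG(R)=\BG\cap\GL_d(R)$. In the simply laced types all roots count as long.

\begin{asmp}\label{asmp}
There are two $\BQ$-homomorphisms $\iota_1,\iota_2:\SL_2\to\BG$ with commuting images, each of which is conjugate over $\BC$ to the root homomorphism of a long root.
\end{asmp}

\begin{thm}\label{thm:general}
Suppose that $\BG$ satisfies Assumption \ref{asmp}, and let $S$ be a non-empty set of primes. If $S$ contains all primes, suppose also that $\BG$ is split. Then every finite index subgroup of $\BG(\BZ[1/S])$ is IG.
\end{thm}

\begin{rem}
An irreducible root system other than $A_1,A_2,G_2$ contains two orthogonal long roots, and their root homomorphisms commute. Every subring of $\BQ$ has the form $\BZ[1/S]$. So Theorem \ref{thm:general} implies Theorem \ref{thm:chevalley}. Assumption \ref{asmp} also holds for the spin group of a rational quadratic form of dimension at least $5$, and for the special unitary group of a Hermitian form over a quadratic field, whenever the Witt index is at least $2$. One takes the two copies of $\SL_2$ acting on a sum of two hyperbolic planes.
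\end{rem}

\begin{prop}[Main Proposition]\label{prop:main}
Let $\gL$ be a finitely generated subgroup of $\SL_2(\BQ)$ which is dense in $\SL_2(\BR)$. Then every homomorphism $\phi:\gL\to\BZ$ vanishes on the unipotent elements of $\gL$.
\end{prop}

We shall use several times that a Zariski dense subgroup of $\SL_2(\BR)$, or of $\BG(\BR)$, is either discrete or dense. Indeed, these groups are connected, and the Lie algebra of the closure is an ideal.

\begin{proof}[Proof of Theorem \ref{thm:LU}]
One of the elements $ul_q^{\pm1}$ has trace $2-|q|\in(-2,2)$. If $q\in\BZ$, it is a non-trivial element of finite order. Otherwise it is elliptic of infinite order, so the Zariski dense group $\gL_q$ is dense. By Proposition \ref{prop:main}, every homomorphism $\gL_q\to\BZ$ kills both generators.
\end{proof}

\medskip

We now prepare the proof of Proposition \ref{prop:main}. Write $c(g)$ for the lower left entry of $g\in\SL_2(\BR)$, and $\|g\|=\|g^{-1}\|$ for its operator norm. Let $\mathbf e$ be the first basis vector of $\BR^2$, which spans the point $\infty\in\BP^1(\BR)$. Then
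\begin{equation}\label{eq:c}
c(g^{-1}g')=\det(g\mathbf e,g'\mathbf e),\qquad c(gug^{-1})=-c(g)^2 .
\end{equation}

Suppose that the proposition fails. After conjugating in $\GL_2(\BQ)$, we have $u\in\gL$ and $\phi(u)\ne0$. Let $U=\langle u\rangle$. If $g=\pm\sm1y01\in\gL$, then a power of $g$ lies in $U$, and $\phi(g)=y\phi(u)$. Applying this to the conjugates of $u$ by upper triangular elements of $\gL$, we see that their diagonal entries are $\pm1$. Since $\phi$ takes integer values, it follows that {\it $U$ has finite index in the stabilizer $\gL_\infty$ of $\infty$}.

Choose a minimal finite set of primes $S_0$ for which $\gL\cap\SL_2(\BZ[1/S_0])$ is not discrete in $\SL_2(\BR)$, and replace $\gL$ by this intersection. Finite generation will not be used again. Fix $p\in S_0$ and let $\gD=\gL\cap\SL_2(\BZ_p)$, which is discrete by minimality. It contains a power of every unipotent element of the original group. In particular it contains $u$ and a unipotent $u'$ which does not fix $\infty$. So $\gD$ is Zariski dense, and $\gL$ is still dense.

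We need two classical facts on such Fuchsian groups. By Shimizu's lemma \cite{Shi}, $|c(\gc)|\ge1$ for every $\gc\in\gD$ not fixing $\infty$. By Beardon's theorem \cite{Bea}, a non-elementary Fuchsian group with a parabolic element has critical exponent greater than $1/2$. Thus
$$
\beta=\limsup_{r\to\infty}\frac{\log\#\{\gc\in\gD:\|\gc\|\le r\}}{\log r}\quad\text{satisfies}\quad 1<\beta\le2 .
$$
Here the upper bound comes from the volume estimate $\#\{\gc\in\gD:\|\gc\|\le r\}=O(r^2)$.

The group $\gL$ acts on the Bruhat--Tits tree of $\SL_2(\BQ_p)$, and $\gD$ is the stabilizer of the standard vertex $o$. Put $\ell(g)=d(o,go)$ and
\begin{gather*}
B(L,r)=\{g\in\gL:\ell(g)\le L,\ \|g\|\le r\},\\
\tau=\lim_{\gep\to0}\ \limsup_{L\to\infty}\frac1L\log|B(L,e^{\gep L})| .
\end{gather*}
If $g,g'\in B(L,r)$ and $go=g'o$, then $g^{-1}g'$ is an element of $\gD$ of norm at most $r^2$. So $O(r^4)$ elements of $B(L,r)$ send $o$ to any given vertex, and $\tau\le\log p$.

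Both $\ell$ and $c$ are constant on each double coset $UgU$. Let $\nu(L,r)$ be the number of double cosets in $\gL$ with $\ell\le L$ and $0<|c|\le r$. The plan is to estimate this number in two ways for very small $r$. It cannot be large, because multiplication by $\gD$ turns each of these double cosets into many bounded elements. On the other hand, the pigeonhole principle gives many pairs $g,g'$ with $g\infty$ close to $g'\infty$, and $\phi$ prevents too many of the products $g^{-1}g'$ from lying in the same double coset.

\begin{lem}\label{lem:upper}
For every $0<\gep<1$ there is $C_\gep$ such that
$$
\nu(L,r)\le C_\gep\, r^{\beta-\gep}e^{(\tau+\gep)L}\qquad\text{for all } L\ge0,\ 0<r\le1 .
$$
Moreover, $\tau>0$.
\end{lem}

\begin{proof}
A double coset with $0<|c|\le1$ has a representative whose diagonal entries are within $|c|$ of $1$. Its upper right entry is then at most $3$ in absolute value. Hence
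\begin{equation}\label{eq:nu1}
\nu(L,1)\le|B(L,5)|=O_\gep(e^{(\tau+\gep)L}).
\end{equation}

For $\gc\in\gD$, the number $|c(\gc)|$ depends only on the point $\gc\infty$. Let $\mathcal C_T$ be the set of these points with $T<|c(\gc)|\le2T$. It is invariant under $\BZ$. By \eqref{eq:c} and Shimizu's lemma, distinct points of $\mathcal C_T$ are at least $1/(4T^2)$ apart. Let $D(T)=|\mathcal C_T\cap[0,1)|$.

We first show that $\limsup_{T\to\infty}\log D(T)/\log T\ge\beta$. If $\gc\infty\in\mathcal C_T\cap[k,k+1)$, then $\|\gc\mathbf e\|\ge T(1+|k|)/3$. The elements of $\gD$ with a given value of $\gc\infty$ have the same first column up to sign, and they lie in finitely many cosets of $U$. So $O\big(r/(T(1+|k|))\big)$ of them have norm at most $r$. Summing over $|k|=O(r/T)$ and over $T=2^i\in[1/2,r]$, we obtain
$$
\#\{\gc\in\gD:\|\gc\|\le r\}=O\Big(r+r\log r\sum_T D(T)/T\Big).
$$
Since $\beta>1$, the assertion follows.

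Next we claim that
\begin{equation}\label{eq:step}
\nu(L,10Tr)\ge D(T)\,\nu(L,r).
\end{equation}
For every $x\in\mathcal C_T\cap[0,1)$ fix $\gc_x\in\gD$ with $\gc_x\infty=x$. Given $x$ and a double coset counted by $\nu(L,r)$, choose a representative $g$ with $\theta=g\infty-\gc_x^{-1}\infty\in[4,5)$. Then $\ell(\gc_xg)=\ell(g)$,
$$
c(\gc_xg)=\theta\, c(\gc_x)c(g),\qquad \gc_xg\infty=x-\frac1{\theta c(\gc_x)^2}\in\Big(x-\frac1{4T^2},\,x\Big).
$$
So $U\gc_xgU$ is counted by $\nu(L,10Tr)$. By the separation of $\mathcal C_T$, this double coset determines $x$, then the coset $\gc_xgU$, and then $UgU$. This proves \eqref{eq:step}.

Choose $T\geq 1$ with $D(T)\ge(10T)^{\beta-\gep}$. Iterating \eqref{eq:step} gives $\nu(L,r)\le(10Tr)^{\beta-\gep}\nu(L,1)$ for $r\le1$. Together with \eqref{eq:nu1} this is the required bound.

Finally, by density there is $g_0\in\gL$ with $0<|c(g_0)|<1$. Let $g_{k+1}=g_kug_k^{-1}$. Then $|c(g_k)|=|c(g_0)|^{2^k}$ and $\ell(g_k)\le2^k\ell(g_0)$. Applying the bound to $Ug_kU$ and letting $k\to\infty$, $\gep\to0$, we get $\tau\ell(g_0)\ge-\beta\log|c(g_0)|>0$.
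\end{proof}

The next lemma provides a free semigroup which almost realizes the rate $\tau$.

\begin{lem}\label{lem:alphabet}
For every $0<\gep<\tau$ there are $L_0>0$ and $\gS\subset B(L_0,e^{\gep L_0})$, with $|\gS|\ge e^{(\tau-\gep)L_0}$, which have the following property. If $x,x'$ are words of equal length in the alphabet $\gS$, with different first letters, then $xo\ne x'o$ and the midpoint of $[xo,x'o]$ is within distance $L_0$ of $o$. In particular, a word $x$ of given length is determined by the vertex $xo$.
\end{lem}

\begin{proof}
The elements $u$ and $u'$ fix no common end of the tree. So there is $k\geq 1$ such that they fix no common vertex at distance $k$ from $o$.

Let $\eta=\gep/10$. For arbitrarily large $L_0$ the set $B(L_0,e^{\eta L_0})$ has at least $e^{(\tau-\eta)L_0}$ elements, and so it sends $o$ to at least $e^{(\tau-6\eta)L_0}$ vertices. Losing only a factor $O(L_0)$, we extract a subset $\gS$ such that
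\begin{enumerate}
\item all $b\in\gS$ have the same value $\ell(b)=m>2k$,
\item the vertices $bo$ are at mutual distances greater than $2k$, and
\item for each sign, all the segments $[o,b^{\pm1}o]$ pass through the same vertex $x^\pm$ at distance $k$ from $o$.
\end{enumerate}
If $x^+=x^-$, multiply $\gS$ on the left by whichever of $u,u'$ moves $x^+$. We may thus assume that $x^+\ne x^-$. The bounds on the size and on the norms hold when $L_0$ is large.

The segments $[o,x^+]$ and $[o,x^-]$ share $j<k$ edges. For a word $x=b_1\cdots b_n$, the broken path through $o,b_1o,b_1b_2o,\dots,xo$ backtracks by exactly $j$ edges at every junction. Since $m>2j$, we have $\ell(x)=nm-2j(n-1)$, and $[o,xo]$ begins with the first $m-j$ edges of $[o,b_1o]$. If $x'=b_1'\cdots b_n'$ with $b_1'\ne b_1$, then by (2) the segments $[o,xo]$ and $[o,x'o]$ separate after fewer than $m-k$ edges. As they have equal length, they separate at the midpoint of $[xo,x'o]$.
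\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Fix $0<\gep<\min(1/2,\tau/10)$, and take $L_0$ and $\gS$ from Lemma \ref{lem:alphabet}. Let $\gS^j\subset\gL$ be the set of words of length $j$. For large $n$ put
$$
N=|\gS|^n,\qquad\rho=N^{-1/2},\qquad Y=\rho^{-1/2},\qquad\sigma=e^{\gep nL_0}.
$$
Every word of length at most $n$ has norm at most $\sigma$, and $\phi$ is $O(n)$ on these words. We write $P\preceq Q$ if $P\le C\sigma^AQ$, where $C$ does not depend on $n$, and {\it $A$ depends only on $p$}. Thus $n\preceq1$. Also $N^\gep\preceq1$, because $N$ is at most the number of vertices within distance $nL_0$ of $o$.

Divide $\BP^1(\BR)$ into $\lceil1/\rho\rceil$ arcs of equal angle. For an arc $I$ let $N_I$ be the number of $g\in\gS^n$ with $g\infty\in I$. We shall estimate
$$
\mathcal E=\sum_I\frac{N_I^2}{W(I)}
$$
from both sides, for the following weights $W(I)$. Let $F=B(2L_0,2\sigma^2Y)$. For a word $w$, let $M(I,w)$ be the number of $\gc\in F$ such that $\|(w\gc)^{-1}\xi\|\le\sigma^2$ for some unit vector $\xi$ with direction in $I$. Put
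$$
W(I)=1+\sum_{j=0}^{n-1}|\gS|^{-j}\sum_{w\in\gS^j}M(I,w).
$$

{\it The lower bound.} The set $\{\gc\in\gL:\ell(\gc)\le2L_0\}$ is a finite union of cosets of $\gD$. Hence
$$
\sum_{\gc\in F}\|\gc\|^{-1}=O\big((\sigma^2Y)^{\beta-1+\gep}\big)\preceq Y^{\beta-1}.
$$
Since $\|(w\gc)^{-1}\|\ge\|\gc\|/\sigma$, the directions of the unit vectors with $\|(w\gc)^{-1}\xi\|\le\sigma^2$ lie in an arc of angle at most $\pi\sigma^3/\|\gc\|$. As $\rho\|\gc\|\preceq1$ for $\gc\in F$, this arc meets $\preceq1/(\rho\|\gc\|)$ of the arcs $I$. Therefore $\sum_IW(I)\preceq\rho^{-1}Y^{\beta-1}=\rho^{-(\beta+1)/2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:lower}
\mathcal E\ge\frac{N^2}{\sum_IW(I)}\succeq N^2\rho^{(\beta+1)/2}.
\end{equation}

{\it The upper bound.} The number $\mathcal E$ is the sum of $1/W(I)$ over the pairs $g,g'\in\gS^n$ for which $g\infty$ and $g'\infty$ lie in a common arc $I$. If $g\infty=g'\infty$, then $g'o\in g\gL_\infty o$, and the size of this set is bounded. So such pairs contribute $O(N)=O(N^2\rho^2)$, which is $O(N^2\rho^\beta)$.

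Write any other pair as $(wx,wx')$, where $w\in\gS^j$ and the words $x,x'\in\gS^{n-j}$ have different first letters. The element $h=x^{-1}x'$ satisfies
$$
\|h\|\le\sigma^2,\qquad\ell(h)\le2(n-j)L_0,\qquad0<|c(h)|\le r_0:=\pi\sigma^2\rho,
$$
the last by \eqref{eq:c}. Our choice of $\gep$ gives $r_0\le1$ for large $n$.

Fix $j$, $w$ and the double coset $\mathcal D=UhU$. Let $h_0=\sm{\alpha}{\alpha'}{c}{\delta}\in\mathcal D$ come from one of the corresponding pairs. For any of these pairs we have
$$
h=u^ah_0u^b=\begin{pmatrix}\alpha+ac&\alpha'+a\delta+b(\alpha+ac)\\c&\delta+bc\end{pmatrix}
$$
with unique $a,b\in\BZ$. Here is the point where $\phi$ is used: since $(a+b)\phi(u)=\phi(h)-\phi(h_0)$, we have $|a+b|=O(n)$. All entries of $h$ and $h_0$ are at most $\sigma^2$ in absolute value. So the first row gives
$$
|a|\cdot|\delta-\alpha-ac|\le|a\delta+b(\alpha+ac)|+|a+b|\,|\alpha+ac|\preceq1 .
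$$
Hence $a$ is at distance $\preceq|c|^{-1/2}$ from $0$ or from $(\delta-\alpha)/c$. As $|c|\preceq\rho$, the possible values of $a$ are covered by $\preceq(\rho/|c|)^{1/2}$ disjoint intervals of length $Y$. Divide the pairs with the given $j,w,\mathcal D$ into {\it packets}, according to the interval containing $a$.

We claim that each packet contributes at most $|\gS|^j$ to $\mathcal E$. Let $(wx,wx')$ belong to the packet, with $wx\infty\in I$. If $(wy,wy')$ is any member of the packet, then $y^{-1}y'=u^ax^{-1}x'u^b$ for some new integers $a,b$ with $|a|\le Y$. Put
$$
\gc=xu^{-a}y^{-1}=x'u^by'^{-1}.
$$
Then $\gc yo=xo$ and $\gc y'o=x'o$. Thus $\gc$ determines $y$ and $y'$. It also carries the midpoint of $[yo,y'o]$ to that of $[xo,x'o]$, so $\ell(\gc)\le2L_0$ by Lemma \ref{lem:alphabet}. Since $\|\gc\|\le\sigma^2(1+Y)$, we get $\gc\in F$. Finally
$$
(w\gc)^{-1}wx\mathbf e=y\mathbf e,\qquad\|y\mathbf e\|\le\sigma,\qquad\|wx\mathbf e\|\ge\sigma^{-1},
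$$
so $\gc$ is counted by $M(I,w)$. The packet therefore has at most $M(I,w)\le|\gS|^jW(I)$ members. This holds for the arc $I$ of each of its members, and the claim follows.

Summing over $j$, $w$, $\mathcal D$ and the packets, we obtain
$$
\mathcal E\preceq N^2\rho^\beta+\sum_{j=0}^{n-1}|\gS|^{2j}\sum_{\mathcal D}\big(\rho/|c(\mathcal D)|\big)^{1/2},
$$
where $\mathcal D$ runs over the double cosets with $\ell\le2(n-j)L_0$ and $0<|c|\le r_0$. Split the inner sum into dyadic ranges of $|c|$ and apply Lemma \ref{lem:upper}. Since $\beta-\gep>1/2$, the inner sum is
$$
O\big(\rho^{1/2}r_0^{\beta-\gep-1/2}e^{2(\tau+\gep)(n-j)L_0}\big)\preceq\rho^\beta|\gS|^{2(n-j)}.
$$
Hence $\mathcal E\preceq N^2\rho^\beta$.

Comparing this with \eqref{eq:lower} gives $N^{(\beta-1)/4}\preceq1$. Letting $n\to\infty$, we find that
$$
(\tau-\gep)(\beta-1)\le4A\gep,
$$
where $A$ depends only on $p$. As $\tau>0$ and $\beta>1$, this is false for small $\gep$.
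\end{proof}

\medskip

We turn to a group $\BG$ satisfying Assumption \ref{asmp}. Let $\fg$ be the Lie algebra of $G=\BG(\BR)$ and $\kappa$ its Killing form. Let $e_i,h_i,f_i$ be the standard triple of $\iota_i$. The eigenvalues of $\ad\,h_i$ lie between $-2$ and $2$, and the eigenspaces for $\pm2$ are spanned by $e_i$ and $f_i$. So as a module for $\SL_2\times\SL_2$, the algebra $\fg$ is the sum of the two copies of $\mathfrak{sl}_2$ and of copies of $V_1\otimes V_2$, $V_1$, $V_2$ and the trivial module, where $V_i$ is the standard module of the $i$-th factor.

Let $\fg_{a,b}$ denote the joint eigenspaces of $h_1,h_2$. The eigenspaces of $h_1$ with non-zero eigenvalue generate an ideal, hence all of $\fg$, so they cannot all commute with $e_2$. Thus $V_1\otimes V_2$ does occur, that is, $\fg_{1,1}\ne0$.

Theorem \ref{thm:general} will follow from an arithmeticity criterion in which no relation between the two given elements is assumed.

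\begin{prop}\label{prop:rigid}
Let $H\le\BG(\BQ)$ be dense in $G$. Suppose that for some rational $a\ne0$ it contains a $\BG(\BQ)$-conjugate of $\exp(af_1)$ and a $\BG(\BQ)$-conjugate of $\exp(ae_1+ae_2)$. Then $H\cap\BG(\BZ)$ has finite index in $\BG(\BZ)$.
\end{prop}

\begin{lem}\label{lem:root}
Under these hypotheses there are a prime $p$ and a rational long root vector $Z$ such that $\exp(\BZ[1/p]Z)\subset H$.
\end{lem}

\begin{proof}
Conjugating $H$ and rescaling the triples, we may assume that $H$ contains $\exp e$, where $e=e_1+e_2$, and $\exp X_0$, where $X_0$ is conjugate to a positive multiple of $f_1$. The orbit $\mathcal O=\Ad(G)X_0$ contains all positive multiples of $f_1$. The subspace
$$
\fa=(\ad\,e)^2\fg=\BR e_1\oplus\fg_{1,1}\oplus\BR e_2
$$
is rational. It is abelian, being the eigenspace of the largest eigenvalue of $h_1+h_2$.

Let $C$ be the centralizer of $e$ in $G$, and $\mathfrak c$ its Lie algebra. We have
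$$
[\mathfrak c,f_1]+\BR f_1=[\fg,f_1],
$$
as one checks on each summand on which $f_1$ acts non-trivially. On the first $\mathfrak{sl}_2$, use $e_1\in\mathfrak c$. On $V_1$, the highest weight vector lies in $\mathfrak c$. On $V_1\otimes V_2$, the vectors $v_+\otimes v_+$ and $v_+\otimes v_--v_-\otimes v_+$ lie in $\mathfrak c$, and $f_1$ maps them to a basis of $v_-\otimes V_2$. It follows that
$$
\Omega=\{\Ad(z)(sf_1):z\in C,\ 0<s<1\}
$$
is open in $\mathcal O$. Since $H$ is dense, the set $\Omega\cap\Ad(H)X_0$ is dense in $\Omega$, and therefore spans $\fg$.

Take $X=\Ad(z)(sf_1)$ in this set. Let primes denote images under $\Ad(z)$, so that $e=e_1'+e_2'$ and $X=sf_1'$. The number $s=\kappa(X,e)/\kappa(f_1,e_1)$ is rational. A word in $\exp e$ and $\exp X$ is equal to $z\iota_1(g)z^{-1}\exp(ke_2')$, where $g$ is the same word in $u$ and $l_s$, and $k$ is the exponent sum of $u$. By Theorem \ref{thm:LU}, there is such a word with $g=1$ and $k\ne0$. Hence $H$ contains $\exp(ke_2')$, and so also $\exp(ke_1')$.

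Now $(\ad\,e)^2X=-2se_1'$. As $X$ varies, these vectors span $\fa$. We conclude that {\it every rational vector of $\fa$ has a non-zero rational multiple whose exponential lies in $H$}.

Fix one such $X$ and drop the primes. The vectors $e_1,e_2,f_1,h_1$ are still rational, and so is the subspace $\fg_{1,1}\subset\fa$. Consider the map
$$
\fg_{1,1}\times\fg_{1,1}\to\BR e_2,\qquad(E,E')\mapsto[E,[f_1,E']].
$$
It is symmetric, since $[E,E']=0$. It is non-zero, since its pairing with $f_2$ is $-\kappa(E,[f_2,[f_1,E']])$ and $\ad f_2\,\ad f_1$ maps $\fg_{1,1}$ onto $\fg_{-1,-1}$. So there is a rational $E\in\fg_{1,1}$ with $\exp E\in H$ and $Z_0=[E,[f_1,E]]\ne0$.

The vectors $E$, $[f_1,E]$, $Z_0$ span a Heisenberg algebra centralized by $e_2$, and the first two span a copy of $V_1$. If $g\in\gL_s$ has first column $(\alpha,c)$, then conjugating $\exp E$ by the corresponding word in $\exp e$ and $\exp X$ gives $\exp(\alpha E+c[f_1,E])\in H$. The commutator of $\exp E$ with this element is $\exp(cZ_0)$.

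By \eqref{eq:c}, $|c|$ takes all the values $s^{2^k}$, $k\ge0$. Write $s=r/m$ in lowest terms, so that $m>1$. These values generate the additive group $r\BZ[1/m]$. Take $Z=rZ_0$ and any prime $p$ dividing $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Let $Z$ and $p$ be as in Lemma \ref{lem:root}. We recall some standard facts on long root vectors. The stabilizer of the line $\BR Z$ is a parabolic $\BQ$-subgroup. The group $V$ of real points of its unipotent radical is a Heisenberg group with center $\exp(\BR Z)$. Call $Z'\in\Ad(G)Z$ {\it opposite} to $Z$ if $\kappa(Z,Z')\ne0$. By the Bruhat decomposition, $V$ acts simply transitively on the lines spanned by the opposite vectors. For each opposite $Z'$ there is a homomorphism $\iota:\SL_2(\BR)\to G$ with $\iota\sm1y01=\exp(yZ)$ and $\iota(l_{\lambda y})=\exp(yZ')$ for all $y$, where $\lambda\ne0$ is rational if $Z'$ is. The element $\iota\sm t00{1/t}$ acts on the vector space $V/[V,V]$ as multiplication by $t$.

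Let $Z'\in\Ad(H)Z$ be opposite to $Z$. Then $H$ contains $\iota\sm1y01$ and $\iota(l_{\lambda y})$ for all $y\in\BZ[1/p]$. Choose $t=p^j>1$ with $t-1\in\lambda\BZ[1/p]$. The identity
$$
\begin{pmatrix}t&0\\0&1/t\end{pmatrix}=l_{(1-t)/t}\;u\;l_{t-1}\begin{pmatrix}1&-1/t\\0&1\end{pmatrix}
$$
shows that $\iota\sm t00{1/t}\in H$.

Fix one such $Z'$ and put $\chi(t)=\iota\sm t00{1/t}$. Any other one has homomorphism $v\iota v^{-1}$ for some $v\in V$. Since $H$ is dense, the elements $v$ which occur are dense in $V$. For each of them there is $t=p^j>1$ such that both $\chi(t)$ and $v\chi(t)v^{-1}$ lie in $H$. So
$$
v\chi(t)v^{-1}\chi(t)^{-1}\in H\cap V,
$$
and the image of this element in $V/[V,V]$ is $(1-t)$ times that of $v$. Hence finitely many elements of $H\cap V$ span $V/[V,V]$. Suitable powers of them lie in $\BG(\BZ)$ and generate a discrete Zariski dense subgroup of $V$, which is a lattice in $V$ \cite[Theorem 2.1]{Ra72}.

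The group $H\cap\BG(\BZ)$ contains a power of every $H$-conjugate of $\exp Z$, so it is Zariski dense. The real rank of $G$ is at least $2$, by Assumption \ref{asmp}. We now apply the theorem of Benoist and Miquel \cite{BM}, which for subgroups of arithmetic groups goes back to Raghunathan and Venkataramana \cite{Ra76,Ve}: {\it a discrete Zariski dense subgroup of a simple real algebraic group of real rank at least two, which contains a lattice of the unipotent radical of a proper parabolic subgroup, is a lattice}. Thus $H\cap\BG(\BZ)$ is a lattice in $G$, and has finite index in $\BG(\BZ)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\gC$ have finite index in $\BG(\BZ[1/S])$, and let $H\le\gC$ meet every conjugacy class of $\gC$.

We first check that $H$ is Zariski dense. If some prime $l$ is not in $S$, then $H$ maps onto the reduction of $\gC$ modulo every power of $l$. So $H$ is $l$-adically dense in the Zariski dense group $\gC$.

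If $S$ contains all primes, then $\BG$ is split and $\gC=\BG(\BQ)$, because this group is generated by divisible subgroups. The Zariski closure $\mathbb M$ of $H$ contains a maximal torus of $\BG$, since a split maximal torus has a rational element generating a Zariski dense subgroup. It also contains a regular unipotent element $x$. A Borel subgroup of $\mathbb M^\circ$ containing $x$ lies in a Borel subgroup $\mathbb B$ of $\BG$ and contains a maximal torus of $\mathbb B$. As $\log x$ has a non-zero component in every simple root space, it is equal to $\mathbb B$. So $\mathbb M$ is a parabolic $\BQ$-subgroup. But $\BG$ has a $\BQ$-anisotropic maximal torus \cite[Theorem 6.21 and \S7.1]{PR}, and a regular rational element of that torus lies in no proper parabolic $\BQ$-subgroup. Hence $\mathbb M=\BG$.

For $p\in S$, the matrix $\sm0{-1}1{1/p}$ generates an infinite group which is bounded in $\SL_2(\BR)$ and unbounded in $\SL_2(\BQ_p)$. A power of its image under $\iota_1$ lies in $\gC$, and is therefore conjugate into $H$. Thus $H$ is unbounded in $\BG(\BQ_p)$ for every $p\in S$. Also $H$ is not discrete in $G$, so it is dense. The group $\gC$ contains $\exp(af_1)$ and $\exp(ae_1+ae_2)$ for a suitable integer $a>0$. By Proposition \ref{prop:rigid}, $H$ contains a finite index subgroup of $\BG(\BZ)$.

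The last step is a known argument, cf.\ \cite{LZ}. Let $\overline H$ be the closure of $H$ in the restricted product $G_S$ of the groups $\BG(\BQ_p)$, $p\in S$. By strong approximation \cite[Theorem 7.12]{PR}, $\overline H$ is open. By a theorem of Tits \cite{Pra}, together with \cite[Theorem 7.6]{PR}, an unbounded open subgroup of $\BG(\BQ_p)$ is the whole group. So $\overline H$ projects onto $\BG(\BQ_p)$. Then $\overline H\cap\BG(\BQ_p)$ is an open normal subgroup of $\BG(\BQ_p)$. It contains every unipotent element, so it is unbounded, and it is the whole group as well. It follows that $\overline H=G_S$.

Since $\BG(\BZ)$ is the intersection of $\BG(\BZ[1/S])$ with an open subgroup of $G_S$, we get
$$
\BG(\BZ[1/S])=H\cdot\BG(\BZ).
$$
Therefore $H$ has finite index in $\gC$, and $H=\gC$ by Jordan's theorem.
\end{proof}

\begin{rem}
The argument has two limitations. It needs $S\ne\emptyset$, since the elliptic elements of infinite order are what make $H$ dense in $G$. So it says nothing about $\BG(\BZ)$, or about the cocompact lattices considered in \cite{GM}. It also needs the second copy of $\SL_2$, which turns a relation in $\gL_s$ into a new root element, and this excludes the types $A_1$, $A_2$ and $G_2$. In particular, we do not prove that $\SL_2(\BQ)$ is IG, nor that the groups $\gL_q$ of Theorem \ref{thm:LU} are $S$-arithmetic.
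\end{rem}

\end{document}
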